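\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\title{Sheaves on compact Lie groups and compactified universal centralizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}{Definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\J}{\overline{J}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Perf}{\mathrm{Perf}^{sh}}
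\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a compact connected Lie group and $J$ the universal centralizer of its Langlands dual. A smooth projective Weyl-invariant fan refining the Weyl chambers determines a conic Lagrangian $\Lambda\subset T^*K$ and a fibrewise compactification $\J$ of $J$. We prove that conjugation-equivariant constructible sheaves on $K$ with microsupport in $\Lambda$ are equivalent to perfect complexes on $\J$, suitably regraded, and that convolution corresponds to tensor product. This extends the coherent-constructible correspondence from tori to all compact connected groups.

We give two applications. The first is a homological mirror symmetry theorem for Peterson varieties in every Lie type. The second expresses the equivariant cohomology of surface group representation varieties through tensor powers of a single complex on $\J$, with no equivariant formality hypothesis.
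\end{abstract}

\section{Introduction}

\subsection{Sheaves on a compact group}\label{intro}

Let $K$ be a compact connected Lie group with maximal torus $T$ and Weyl group $W$. Denote by $D_K(K)$ the dg category of bounded $\R$-constructible complexes\footnote{Coefficients are complex and functors are derived.} on $K$, equivariant under conjugation. The group law $m$ defines a convolution $F*F'=m_*(F\boxtimes F')$, whose unit is the skyscraper sheaf $\delta$ at the identity. Given equivariant maps $f_i:Y_i\to K$ from compact analytic manifolds, the cohomology of a fibre of their product is a stalk of $f_{1*}\C*\dots*f_{n*}\C$. Representation varieties of surface groups are fibres of this kind. The purpose of this paper is to construct a Fourier transform that turns convolution into a tensor product.

Call a fan $\Sigma$ in $\lie t^*$ \emph{admissible} if it is smooth with respect to the weight lattice, projective, $W$-stable, and subdivides the Weyl chambers. All points in the relative interior $\sigma^\circ$ of a cone $\sigma\in\Sigma$ have the same coadjoint stabilizer $L_\sigma$, and the weights lying in $\sigma$ extend to characters of $L_\sigma$. Let $H_\sigma\subset L_\sigma$ be their common kernel, and set
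$$\Lambda:=\bigcup_{\sigma\in\Sigma}K\cdot(H_\sigma\times\sigma^\circ)\ \subset\ K\times\lie k^*=T^*K,$$
where $K$ acts by conjugation. Let $D_{K,\Lambda}(K)\subset D_K(K)$ consist of the complexes with microsupport in $\Lambda$.

Let $\check G$ be the complex Langlands dual group and $\lie s\subset\check{\lie g}$ a Kostant slice. The \emph{universal centralizer} is
$$J:=\{(g,x)\in\check G\times\lie s\mid \Ad_gx=x\}.$$
The fan $\Sigma$ determines a smooth projective toroidal compactification $\check G_\Sigma$ of $\check G$. Let $\J$ be the closure of $J$ in $\check G_\Sigma\times\lie s$. It is a smooth variety with an action of $\C^\times$. For a $\C^\times$-variety $Y$, the category $\Perf(Y)$ of \emph{sheared} perfect complexes is obtained by adding twice the weight to the cohomological degree (see \S\ref{shear}). It is generated by equivariant vector bundles, with
\begin{equation}\label{shearhom}
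\Hom^k(E,E')=\bigoplus_{i+2j=k}\Ext_Y^i(E,E')_{\text{weight }j}.
\end{equation}

\begin{thm}\label{main}
For every compact connected Lie group $K$ and admissible fan $\Sigma$, there is an equivalence of dg categories
$$\kappa:D_{K,\Lambda}(K)\ \xrightarrow{\ \sim\ }\ \Perf(\J)$$
with $\kappa(\delta)\cong\cO_{\J}$, and a natural isomorphism $\kappa(F*F')\cong\kappa(F)\otimes\kappa(F')$.
\end{thm}

The last assertion is an isomorphism of bifunctors. We do not assert that it respects the associativity and commutativity constraints.

If $K$ is simply connected, the Weyl chambers themselves form an admissible fan. In this case
\begin{equation}\label{weylskeleton}
\Lambda=\{(k,\xi)\mid k\in[K_\xi,K_\xi]\},
\end{equation}
where $K_\xi$ is the stabilizer of $\xi$, and $\J$ is the family of regular Hessenberg varieties studied by B\u alibanu \cite{Bal2}. Its nilpotent fibre is the Peterson variety $\mathrm{Pet}(\check G)$, on which $\C^\times$ acts through the principal cocharacter. Forgetting equivariance corresponds to passing to this fibre.

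\begin{thm}\label{peterson}
Let $K$ be simply connected. The dg category $D_\Lambda(K)$ of bounded constructible complexes on $K$ with microsupport in (\ref{weylskeleton}) is equivalent to $\Perf(\mathrm{Pet}(\check G))$.
\end{thm}

Constructible sheaves on $K$ model the Fukaya category of $T^*K$ \cite{NZ,Na}, so Theorem \ref{peterson} says that the pair $(T^*K,\Lambda)$ is mirror to the Peterson variety.

When $K$ is a torus, $\J$ is the product of a toric variety and a vector space, and Theorem \ref{main} is a form of the \emph{coherent-constructible correspondence}. That correspondence was proposed by Bondal \cite{Bo}, developed by Fang-Liu-Treumann-Zaslow \cite{FLTZ} and Treumann \cite{Tr}, and completed by Kuwagaki \cite{Ku}. Zhou \cite{Zh} gave another proof in the smooth projective case. For nonabelian $K$, Teleman \cite{Te} related equivariant \emph{locally constant} complexes on $K$ to sheaves on the open set $J$, using a theorem of Bezrukavnikov-Finkelberg-Mirkovi\'c \cite{BFM}. The sheaves $f_*\C$ above are rarely locally constant, and Theorem \ref{main} shows that singularities are accounted for by compactifying $J$. The mirror theorems of Jin \cite{Jin} and Jin-Yun \cite{JY} are of a different kind, since there $J$ and its affine analogue appear on the symplectic side.

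\subsection{Representation varieties}

Our starting point is Baird's study \cite{Ba} of the varieties
$$\mathcal R^g_K(c):=\{(k_0,\dots,k_g)\in K^{g+1}\mid k_0^2\cdots k_g^2=c\},$$
which parametrize flat bundles on a punctured nonorientable surface. For regular $c$, he proves that the GKM-sheaf of $\mathcal R^g_K(c)$ is a convolution power of the one for $g=1$. Its sections split according to the characters of the $2$-torsion subgroup of $T$, which are the $2$-torsion points of the dual torus. This suggests a role for $\check G$. The GKM-sheaf sees only the one-skeleton of the $T$-action, and Baird relies on equivariant formality to recover the cohomology from it. He also shows that formality fails for $SU(4)$ and regular $c$. Theorem \ref{main} gives a product formula that needs no such hypothesis.

Let $w_0\in W$ be the longest element and let $\zeta$ be the central element $\exp(\check\rho)$, where $\check\rho$ is half the sum of the positive coroots. Choose $\Sigma$ so that $\{\xi\in\lie t^*\mid w_0\xi=-\xi\}$ is a union of cones. This can always be arranged by subdividing.

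\begin{thm}\label{surfaces}
There are objects $\mathcal C$ and $\mathcal E_c$, $c\in K$, of $\Perf(\J)$ such that for all $g\ge0$ and $c\in K$,
$$H^*_{Z_K(c)}(\mathcal R^g_K(c))\cong\mathbb H^*\big(\J,\ \mathcal C^{\otimes(g+1)}\otimes\mathcal E_{\zeta^{g+1}c}\big).$$
\end{thm}

The orientable analogue is given in \S\ref{reps}.

The proof of Theorem \ref{main} runs as follows. In \S\ref{polytopes} we attach invertible sheaves on $K$ to $W$-invariant polytopes, and show that finitely many of them detect every nonzero object of $D_{K,\Lambda}(K)$. In \S\ref{loops} we show that morphisms between them are homology groups of spaces of loops of bounded velocity. We identify these with the homology of unions of affine Schubert varieties, and deduce that the resulting dg algebra is formal. In \S\ref{centralizer} we recognize it as a homogeneous coordinate ring of $\J$, construct the equivalence, and adjust it to respect products.

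\section{Polytope sheaves}\label{polytopes}

\subsection{Conventions}

Let $\Pi=\ker(\exp:\lie t\to T)$. An element $v$ of the dual lattice $\Pi^*$ defines the character $e^v(\exp x)=e^{2\pi i\langle v,x\rangle}$. We regard $\lie t^*$ as the $T$-fixed subspace of $\lie k^*$ and trivialize $T^*K$ by left translation. Put $A:=H^*(BK)$. Graded morphism spaces in $D_K(K)$ are finitely generated $A$-modules. The map $(k,l)\mapsto(klk^{-1},k)$ induces a natural isomorphism $F*F'\cong F'*F$.

The microsupport $SS(F)$ of an equivariant complex is that of the underlying complex, and is conormal to the orbits. We use the standard estimates for external products, proper direct images and submersions \cite[5.4.1, 5.4.4, 5.4.5]{KS}. The pull-back under $m$ of the covector $\xi$ at $kl$ is $(\Ad_l\xi,\xi)$. It is conormal to the product of the conjugacy classes of $k$ and $l$ exactly when $k,l\in K_\xi$. Hence
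\begin{equation}\label{ssconv}
SS(F*F')\subset\{(kl,\xi)\mid (k,\xi)\in SS(F),\ (l,\xi)\in SS(F')\}.
\end{equation}

Let $\Sigma^+$ be the set of cones in the dominant chamber, and $v_1,\dots,v_d$ the primitive generators of its rays. The submanifolds $O_\sigma:=K\cdot\sigma^\circ$, $\sigma\in\Sigma^+$, partition $\lie k^*$. For $a\in\R^d$, let $h_a$ be the invariant function on $\lie k^*$ that is linear on each cone and satisfies $h_a(v_i)=a_i$. Call $a$ \emph{nef} if $h_a$ is convex on $\lie t^*$. In this case
$$h_a(\xi)=-\min_{x\in Q_a}\langle\xi,x\rangle\qquad(\xi\in\lie t^*)$$
for a unique $W$-invariant polytope $Q_a\subset\lie t$. All polytopes below are of this form. By Kostant's convexity theorem, $\hat Q_a:=\Ad(K)Q_a$ is a convex semialgebraic set, which meets $\lie t$ in $Q_a$ and is described by $h_a$ in the same way. In particular $\hat Q_{a+b}=\hat Q_a+\hat Q_b$. Fix $p\in\Z^d_{>0}$ such that $P:=Q_p$ has normal fan $\Sigma$. For any $a$, the vector $a+np$ is nef for large $n$.

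For $a\in\R^d$, let $\Lambda(a)\subset T^*K$ be the $K$-stable set whose fibre over $\xi\in\sigma^\circ$, $\sigma\in\Sigma^+$, is
$$\{l\in L_\sigma\mid e^{v_j}(l)=e^{2\pi ia_j}\text{ for all }v_j\in\sigma\}.$$
Then $\Lambda(a)=\Lambda$ for integral $a$. By (\ref{ssconv}), the convolution of complexes microsupported in $\Lambda(a)$ and $\Lambda(b)$ is microsupported in $\Lambda(a+b)$. In particular $D_{K,\Lambda}(K)$ is closed under convolution.

\subsection{The exponential map}

Addition defines a convolution on $\lie k$. The next lemma is a sheaf version of the wrapping theorem of Dooley-Wildberger \cite{DW}, and the proof uses the rescaling of Kashiwara-Vergne \cite{KV}.

\begin{lem}\label{duflo}
There is an invariant ball $U\subset\lie k$ about $0$ such that $\exp_*(E*E')\cong\exp_*E*\exp_*E'$ for all equivariant complexes $E,E'$ with compact support in $U$.
\end{lem}

\begin{proof}
For small $U$ and $|t|<2$, define $m_t:U\times U\to\lie k$ by $m_t(x,y)=t^{-1}\log(\exp(tx)\exp(ty))$ and $m_0(x,y)=x+y$. This is analytic in $(x,y,t)$. Push $E\boxtimes E'\boxtimes\C$ forward along $(x,y,t)\mapsto(m_t(x,y),t)$. It suffices to show that the result is constant in $t$, or equivalently that $\tau=0$ for every covector $(\xi,\tau)$ in its microsupport.

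At some point $(x,y,t)$, such a covector pulls back to one that is conormal to the orbits of $x$ and of $y$ and has no $dt$ component. Suppose $t\neq0$, and let $\eta/t$ be the covector on $K$ corresponding to $\xi$ in the chart $\exp(t\,\cdot)$. As in (\ref{ssconv}), $\exp(tx)$ and $\exp(ty)$ fix $\eta$. Since $U$ is small, $x$ and $y$ lie in $\lie k_\eta$. So does $m_t(x,y)$, and the formula for the derivative of $\exp$ gives $\eta=\xi$. Thus $x,y\in\lie k_\xi$, and for $t=0$ this is immediate. The Campbell-Hausdorff formula now shows that $\langle\xi,m_s(x,y)\rangle=\langle\xi,x+y\rangle$ for all $s$. Therefore $\tau=-\langle\xi,\partial_tm_t(x,y)\rangle=0$.
\end{proof}

Compact convex sets satisfy $\C_C*\C_{C'}\cong\C_{C+C'}$. Write $B(Q):=\exp\hat Q$. Taking stalks in Lemma \ref{duflo} gives the following.

\begin{cor}\label{balls}
If $\hat Q,\hat Q'\subset U$, then multiplication maps $B(Q)\times B(Q')$ onto $B(Q+Q')$ with acyclic fibres.
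\end{cor}

\subsection{Invertible sheaves}

The sheaf $\C_C$ of a compact convex set has convolution inverse $\C_{-C^\circ}[\dim C]$, where $C^\circ$ is the relative interior. Indeed, the stalk of the product at $x$ is $\Gamma_c(C\cap(x+C^\circ))[\dim C]$. For $x\ne0$ this vanishes, because each line parallel to $x$ meets the set in a half-open or empty interval. So we may define
$$\theta(a):=\C_{\hat Q_b}^{-1}*\C_{\hat Q_{b'}},\qquad a=b-b',\quad b,b'\text{ nef}.$$
Up to isomorphism this depends only on $a$, and $\theta(a)*\theta(a')\cong\theta(a+a')$. The support of $\theta(a)$ shrinks to the origin as $a\to0$.

\begin{define}
The \textbf{polytope sheaf} of $a\in\R^d$ is $\Theta(a):=(\exp_*\theta(a/N))^{*N}$, for $N$ large.
\end{define}

For tori these are the twisted polytope sheaves of \cite{FLTZ,Zh}. A closely related family on $SU(n)$, indexed by the Cartan subalgebra, was constructed by Tamarkin \cite{Ta}.

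\begin{lem}\label{theta}
$\Theta(a)$ is independent of $N$ up to isomorphism. Moreover $\Theta(a)*\Theta(b)\cong\Theta(a+b)$, $\Gamma(K,\Theta(a))\cong\C$ and $SS(\Theta(a))\subset\Lambda(a)$.
\end{lem}

\begin{proof}
The first two claims follow from Lemma \ref{duflo} and commutativity, and the third from the K\"unneth formula. Let $b$ be small and nef. The microsupport of $\C_{\hat Q_b}$ consists of the pairs $(x,\xi)$ for which $x$ minimizes $\xi$ on $\hat Q_b$ \cite[5.3.1]{KS}. Take $\xi\in\sigma^\circ$. Then $x$ is a critical point of $\xi$ on its orbit, so $x\in\lie l_\sigma$. Conjugating by $L_\sigma$ moves $x$ into the face of $Q_b$ on which $\xi$ is minimal, so $\langle v_j,x\rangle=-b_j$ for $v_j\in\sigma$. As $x\in\lie k_\xi$, the exponential map carries $(x,\xi)$ to $(\exp x,\xi)$. Thus $SS(\Theta(-b))\subset\Lambda(-b)$. The microsupport of the inverse consists of the pairs $(-x,\xi)$, so $SS(\Theta(b))\subset\Lambda(b)$. The general case follows by convolution.
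\end{proof}

An invertible object has automorphism group $\C^\times$. We fix a generator of each $\Gamma(K,\Theta(a))$, and always use the unique isomorphisms $\Theta(a)*\Theta(b)\cong\Theta(a+b)$ that respect the generators.

\subsection{Detecting nonzero objects}

We first move the parameter $a$ by a non-characteristic deformation, in the spirit of \cite{Zh}.

\begin{lem}\label{round}
If $F\in D_{K,\Lambda}(K)$ and $a\in\R^d$, then $\Hom^*(\Theta(a),F)\cong\Hom^*(\Theta(\lceil a\rceil),F)$.
\end{lem}

\begin{proof}
Put $F'=F*\Theta(-a)$, so that $\Hom^*(\Theta(a+b),F)\cong\Hom^*(\Theta(b),F')$. For $b=-\epsilon p$ this is the equivariant cohomology of $F'$ with supports in $B(\epsilon P)$. By constructibility it agrees, for small $\epsilon$, with cohomology supported at the identity. So we may replace both $a$ and $\lceil a\rceil$ by points of the open cube $\lceil a\rceil-(0,1)^d$.

For $a$ in this cube, $\Lambda(-a)$ contains no nonzero covector at the identity. Hence $F'$ is pulled back from a point on an invariant ball about the identity. For small $b$, the group $\Hom^*(\Theta(b),F')$ then depends only on $\Gamma(K,\Theta(b))\cong\C$. Thus the isomorphism type of $\Hom^*(\Theta(a),F)$ is locally constant on the cube, and so constant.
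\end{proof}

For $\sigma\in\Sigma^+$, let $a_\sigma\in\{0,1\}^d$ have $j$th entry $0$ exactly when $v_j\in\sigma$.

\begin{prop}\label{detect}
Let $F\in D_{K,\Lambda}(K)$. If $\Hom^*(\Theta(a_\sigma),F)=0$ for all $\sigma\in\Sigma^+$, then $F=0$.
\end{prop}

\begin{proof}
We first show that $F$ vanishes near the identity. In exponential coordinates, $\Lambda$ agrees there with $\Lambda_0:=\bigcup_\sigma K\cdot(\lie h_\sigma\times\sigma^\circ)$. Since $\langle\xi,x\rangle=0$ on $\Lambda_0$, the complex $\exp^*F$ is locally constant along rays near $0$. So it agrees near $0$ with a conic equivariant complex $F_0$ microsupported in $\Lambda_0$. By Lemma \ref{round}, $\Hom^*(\theta(\epsilon a_\sigma),F_0)=0$ for small $\epsilon>0$.

Let $E\mapsto E^\wedge$ be the Fourier-Sato transform, whose stalk at $\xi\in\lie k^*$ is $\Gamma_c(\{x\mid\langle\xi,x\rangle\le0\},E)$. This functor and its right adjoint are defined on all complexes, and they are inverse equivalences on conic ones \cite[3.7.9]{KS}. Therefore
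\begin{equation}\label{ft}
\Hom^*(\theta(\epsilon a_\sigma)^\wedge,F_0^\wedge)=0.
\end{equation}

We claim that $\theta(a)^\wedge\cong\C_{\{h_a=0\}}$ when all $a_j\ge0$. Write $a=b-b'$ with $b,b'$ nef. Then $\hat Q_{b'}\subset\hat Q_b$, and restriction gives a map $\C_{\{0\}}\to\theta(a)$ which is an isomorphism on global sections. Push-forward along $\xi:\lie k\to\R$ respects convolution, so $\xi_*\theta(a)$ is the inverse of the constant sheaf on $[-h_a(\xi),h_a(-\xi)]$. If $h_a(\xi)>0$, this inverse is a shifted constant sheaf on the open interval $(-h_a(-\xi),h_a(\xi))$, which has no compactly supported cohomology over $(-\infty,0]$. If $h_a(\xi)=0$, it is supported in $(-\infty,0]$, so $\C_{\lie k^*}=\C_{\{0\}}^\wedge\to\theta(a)^\wedge$ is an isomorphism at $\xi$. The claim follows.

The zero set of $h_{a_\sigma}$ is $K\cdot\sigma$, the union of the $O_\tau$ over the faces $\tau$ of $\sigma$. By induction on $\dim\sigma$, (\ref{ft}) gives $\Hom^*(\C_{O_\sigma},F_0^\wedge)=0$ for every $\sigma$. Suppose $F_0^\wedge\neq0$, and take $\sigma$ of largest dimension such that $O_\sigma$ meets its support. The conormal space to $O_\sigma$ at $\xi\in\sigma^\circ$ is $\lie h_\sigma$, so $SS(F_0^\wedge)$ is conormal to the strata \cite[5.5.5]{KS}. Near $O_\sigma$, the complex $F_0^\wedge$ is thus the extension of a nonzero locally constant complex on $O_\sigma\cong K/L_\sigma\times\sigma^\circ$. As $L_\sigma$ is connected, its lowest cohomology sheaf has a nonzero invariant section. This contradicts the vanishing above, so $F_0=0$.

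Now suppose $F\ne0$, and take $\sigma$ of largest dimension such that $SS(F)$ meets $\Lambda_\sigma:=K\cdot(H_\sigma\times\sigma^\circ)$. The set $\Lambda_\sigma\cong K\times_{L_\sigma}(H_\sigma\times\sigma^\circ)$ is a submanifold of dimension $\dim K$ on which the Liouville form vanishes. It is connected, because $H_\sigma$ is generated by $[L_\sigma,L_\sigma]$ and a subtorus. Near $\Lambda_\sigma$ we have $SS(F)\subset\Lambda_\sigma$, so the involutivity theorem \cite[6.5.2, 6.5.4]{KS} forces $\Lambda_\sigma\subset SS(F)$. But $\Lambda_\sigma$ contains covectors at the identity, near which $F$ vanishes.
\end{proof}

\section{Loop spaces}\label{loops}

\subsection{Paths of bounded velocity}

Let $Q=Q_a$ with $a$ nef. Let $\cP_Q$ be the space of paths $\gamma:[0,1]\to K$ with $\gamma(0)=1$ and
$$\gamma(s)^{-1}\gamma(t)\in B((t-s)Q)\quad\text{whenever $t-s\geq0$ is sufficiently small.}$$
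Let $\Omega_Q\subset\cP_Q$ be the subspace of loops. Corollary \ref{balls} has the following consequences.
\begin{itemize}
\item[(i)] $\cP_Q$ contains every smooth path from $1$ with $\gamma^{-1}\dot\gamma\in\hat Q$, since increments of such a path are limits of products of exponentials.
\item[(ii)] Pointwise multiplication maps $\cP_Q\times\cP_{Q'}$ to $\cP_{Q+Q'}$, since the sets $B(Q)$ are invariant under conjugation.
\item[(iii)] $\cP_Q$ is the inverse limit of the compact spaces $B(Q/N)^N$ over large $N=2^k$, and the transition maps have acyclic fibres.
\end{itemize}
Let $ev:\cP_Q\to K$ be the endpoint map. By (iii), the Vietoris-Begle theorem and continuity of sheaf cohomology,
\begin{equation}\label{paths}
ev_*\C_{\cP_{Q_a}}\cong\Theta(-a).
\end{equation}
We match the constant function $1$ with the chosen generator. The map $\Theta(-a-b)\to\Theta(-a)*\Theta(-b)$ induced by (ii) preserves generators, so it is the isomorphism fixed earlier.

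Let $G$ be the complexification of $K$. We identify the affine Grassmannian $\Gr=G(\C((z)))/G(\C[[z]])$ with the group of based polynomial loops in $K$, where $z=e^{2\pi is}$. Its inclusion into the space $\Omega K$ of continuous based loops is a homotopy equivalence \cite[\S8.6]{PS}. Let $\Gr_Q$ be the union of the Schubert varieties $\Gr_{\le\lambda}$ over dominant $\lambda\in Q\cap\Pi$. It is a subcomplex of $\Gr$ with one even-dimensional cell for each point of $Q\cap\Pi$, and $\Gr_Q\cdot\Gr_{Q'}\subset\Gr_{Q+Q'}$.

\begin{prop}\label{schubert}
Let $a$ be integral and nef, and $Q=Q_a$. Then $\Gr_Q\subset\Omega_Q$, and the inclusion induces an isomorphism in cohomology.
\end{prop}

\begin{proof}
The inclusion is a form of Bernstein's inequality. Take $\gamma\in\Gr_Q$ and $v\in\Pi^*$, and let $\rho$ be the irreducible unitary representation of $K$ with extremal weight $v$. Its weights are at least $-h_a(v)$ on $Q$, so $f(z):=z^{h_a(v)}\rho(\gamma(z))$ is a polynomial. It is unitary on the circle, hence a contraction on the disc. Differentiating $|f(rz)w|^2$ at $r=1$ shows that the Hermitian operator
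$$f^{-1}zf'=h_a(v)+(2\pi i)^{-1}\rho(\gamma^{-1}\dot\gamma)$$
is nonnegative on the circle. So if $\gamma^{-1}\dot\gamma(s)$ is conjugate to $x\in\lie t$, then $\langle v,x\rangle\ge-h_a(v)$ for all $v$. This means that $x\in Q$, and (i) applies.

The surjection $H^*(\Omega K)\to H^*(\Gr_Q)$ factors through $H^*(\Omega_Q)$. It remains to prove that $\dim H^*(\Omega_Q)\le|Q\cap\Pi|$. By continuity of cohomology, it is enough to prove the same bound for $\Omega_{Q'}$, where $Q'=Q+\epsilon P$ and $\epsilon$ is so small that $Q'\cap\Pi=Q\cap\Pi$. By (iii) we may replace $\Omega_{Q'}$ with
$$Z:=\{(e^{x_1},\dots,e^{x_N})\mid x_j\in\hat Q'/N,\ e^{x_1}\cdots e^{x_N}=1\}.$$
This is a compact subset of the manifold of broken geodesic loops. The negative gradient flow of the energy $\frac12\sum|x_j|^2$ moves the $j$th corner with left-trivialized velocity $x_{j+1}-x_j$. Set $x_0=x_1$ and $x_{N+1}=x_N$. Up to an error $O(s^2)$, the flow for a short time $s>0$ changes $e^{x_j}$ into
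$$e^{sx_{j-1}}e^{(1-2s)x_j}e^{sx_{j+1}},$$
which lies in $B(Q'/N)$ by Corollary \ref{balls}. By Nagumo's tangency criterion for closed invariant sets, the forward flow preserves $B(Q'/N)^N$, and hence $Z$.

The critical points in $Z$ are the closed geodesics with velocity in $\hat Q'$. They form one orbit $K/K_\lambda$ for each dominant $\lambda\in Q\cap\Pi$. These orbits lie in the interior of $Z$ and are nondegenerate critical manifolds \cite{Bott}, \cite[\S16]{Mi}. The proof of the Morse-Bott inequalities uses only the forward flow and neighbourhoods of the critical set, so it applies to $Z$. Each $K/K_\lambda$ is simply connected with total Betti number $|W\lambda|$, and the bound follows.
\end{proof}

Define
$$S(a):=H_*^K(\Gr_{Q_a})=\Hom_A(H_K^*(\Gr_{Q_a}),A).$$
This is a free $A$-module in even degrees, and a direct summand of the Pontryagin ring $H_*^K(\Gr)$. We grade it cohomologically.

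\begin{cor}\label{homs}
If $a,b\in\Z^d$ and $b-a$ is nef, then $\Hom^*(\Theta(a),\Theta(b))\cong S(b-a)$. Both composition and convolution of morphisms correspond to the Pontryagin product.
\end{cor}

\begin{proof}
Equivariant global sections identify the constructible category $D_K(pt)$ with perfect modules over $C^*(BK)$, compatibly with tensor products \cite{BL}. So (\ref{paths}), base change and Proposition \ref{schubert} give $\Hom^*(\Theta(-c),\delta)\cong S(c)$ for nef $c\in\Z^d$. By (ii), convolution of such morphisms is the Pontryagin product. In general, we send $s\in S(b-a)$ to $s*\id_{\Theta(b)}$.

The statement about products follows once we know that $s*\id=\id*s$. By naturality of the commutativity isomorphism, the two sides differ by a scalar independent of $s$. On global sections, each acts by the image of $s$ under the surjection $S(b-a)\to H_*^K(pt)=A$. Hence the scalar is $1$.
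\end{proof}

\subsection{Formality}

Convolution and the graded monoid $(\cP_{nP})_{n\ge0}$ make
$$\mathbf S:=\bigoplus_{n\ge0}R\Hom(\Theta(-np),\delta)$$
a graded $A_\infty$-algebra over $C^*(BK)$, with cohomology $S:=\bigoplus_{n\geq 0} S(np)$. We apply the principle that purity implies formality, which goes back to Deligne. See \cite{CH} for a functorial treatment.

\begin{prop}\label{formal}
There are compatible equivalences $C^*(BK)\simeq A$ and $\mathbf S\simeq S$, preserving the grading by $n$, where $A$ and $S$ have zero differential.
\end{prop}

\begin{proof}
By Proposition \ref{schubert}, $\mathbf S$ is the graded $C^*(BK)$-linear dual of the coalgebra of equivariant cochains on the graded monoid $(\Gr_{nP})$. We replace this monoid by an algebraic one. Give $G$ its split form over $\Q$. Let $M_n\subset G[z,z^{-1}]$ be the ind-variety of loops with $g(1)=1$ whose image in $\Gr$ lies in $\Gr_{nP}$. The $M_n$ form a graded monoid over $\Q$, on which $G$ acts by conjugation. Each element of $M_n(\C)$ is uniquely the product of a loop in $\Gr_{nP}$ and an element $g\in G(\C[z])$ with $g(1)=1$. The latter elements form a group contracted by $g(1+s(z-1))$. So $\Gr_{nP}\subset M_n(\C)$ is a homotopy equivalence, compatible with multiplication and with $K$. Consequently $\mathbf S$ is determined by the diagram of $E_\infty$-algebras $C_G^*(Y)$, where $Y$ runs over finite products of the $M_n$, including the empty product, and the arrows are equivariant morphisms defined over $\Q$. We show that this diagram is formal.

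Fix a prime $\ell$ and an embedding $\Z_\ell\subset\C$. Choose $\phi\in\mathrm{Gal}(\overline\Q/\Q)$ whose cyclotomic character $q^{-1}$ has infinite order. The algebra $C_G^*(Y;\Z_\ell)$ is the limit of the cochain algebras, with coefficients $\Z/\ell^k$, of the finite type pieces of the simplicial Borel construction. By the comparison with \'etale cohomology, $\phi$ acts on it naturally in $Y$. The cohomology has finite type, so extension of scalars gives an action on $C_G^*(Y)$. The projections $M_n\to\Gr_{nP}$ are defined over $\Q$, and the $T$-equivariant cohomology of a product of the $\Gr_{nP}$ injects into that of its finite set of fixed points, all of which are rational. Hence $H_G^*(Y)$ is even and $\phi$ acts on $H_G^{2j}(Y)$ by the scalar $q^j$.

Consider the symmetric monoidal functor from evenly graded vector spaces to the $\infty$-category of complexes with an automorphism, which assigns the zero differential and the automorphism $q^j$ in degree $2j$. Over $\C[\phi^{\pm1}]$, derived homomorphisms between pieces with different $j$ vanish, and those between pieces with the same $j$ lie in degrees $0$ and $1$. So the mapping spaces are discrete and the functor is fully faithful. Its essential image contains every $C_G^*(Y)$, because a complex over the principal ideal domain $\C[\phi^{\pm1}]$ is the sum of its cohomology modules. The whole diagram therefore lifts to commutative algebras in graded vector spaces, where it must be $Y\mapsto H_G^*(Y)$.
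\end{proof}

\section{The compactified centralizer}\label{centralizer}

\subsection{The coordinate ring}

We use the following result of \cite{Gi,BFM,BF,YZ}.\footnote{See especially \cite[\S3, \S6]{YZ}. The theorem is usually stated for semisimple groups or groups with one simple factor. It extends to products, and then to finite covers by restricting to a union of components of $\Gr$. Every $K$ finitely covers a product of simple groups and a torus.}

\begin{thm}\label{bfm}
There are compatible ring isomorphisms $A\cong\cO(\lie s)$ and $H_*^K(\Gr)\cong\cO(J)$. The coaction of $H_*^K(\Gr)$ on $IH_K^*(\Gr_{\le\lambda})$, dual to the cup product, corresponds to the representation $V_\lambda\otimes A$ of $J$, where $V_\lambda$ is the irreducible $\check G$-module of highest weight $\lambda$.
\end{thm}

We let $\C^\times$ act on $J$ so that classes of cohomological degree $2j$ have weight $j$.

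We also recall some facts about $\check G_\Sigma$ \cite[Ch.~6]{BK}, \cite{Ti}. Its boundary is a normal crossing divisor with components $D_1,\dots,D_d$. A nonzero matrix coefficient of $V_\lambda$ has order $\min_{w\in W}\langle v_j,w\lambda\rangle$ along $D_j$. So for nef $a\in\Z^d$, the sections of $\cO(a):=\cO(\sum a_jD_j)$ are spanned by the matrix coefficients of the $V_\lambda$ with $\lambda\in Q_a$. The bundle $\cO(p)$ is ample, and we replace $p$ by a multiple to make it very ample. We use the same notation for the restrictions to $\J$.

\begin{prop}\label{ring}
The variety $\J$ is smooth. For each $a\in\Z^d$ and all large $n$, we have $H^0(\J,\cO(a+np))=S(a+np)$ inside $\cO(J)$. The algebra $S$ is finitely generated, $\J=\mathrm{Proj}\,S$, and $S(p)$ embeds $\J$ in a projective space over $\lie s$.
\end{prop}

\begin{proof}
Smoothness is proved as in the wonderful case \cite{Bal2}. The action map from the trivial bundle $\check{\lie g}\oplus\check{\lie g}$ to the logarithmic tangent bundle of $\check G_\Sigma$ is surjective \cite{Br}. Its kernel $\mathcal N$ has fibre $\{(\Ad_gx,x)\}$ at $g\in\check G$. The projection $\mathcal N\to\check{\lie g}\oplus\check{\lie g}$ is equivariant and $\lie s$ is transverse to adjoint orbits. So this projection, and its restriction over each $\check G\times\check G$-orbit, is transverse to $\lie s\times\lie s$. The preimage of $\lie s\times\lie s$ is therefore smooth, and its part over $\check G$ is dense. That part is $J$, so the preimage is $\J$.

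The map $H^*(\Gr_{\le\lambda})\to IH^*(\Gr_{\le\lambda})$ is injective, because the source is pure \cite{BE}. Hence the action map $H_K^*(\Gr_{\le\lambda})\to\mathrm{End}_A\,IH_K^*(\Gr_{\le\lambda})$ is injective modulo the augmentation ideal of $A$. Both modules are graded and free, so this map is split injective and its dual is surjective. By Theorem \ref{bfm}, the matrix coefficients of $V_\lambda$ therefore span $H_*^K(\Gr_{\le\lambda})$ over $A$. Summing over $\lambda$, we see that for nef $a$, the module $S(a)$ is the image of $H^0(\check G_\Sigma\times\lie s,\cO(a))$ in $\cO(J)$. The remaining claims follow from Serre's theorems.
\end{proof}

In particular the $\C^\times$-action extends to $\J$. It linearizes each $\cO(a)$, viewed as a sheaf of rational functions.

\subsection{Sheared complexes}\label{shear}

Let $Y$ be a quasi-projective $\C^\times$-variety with a linearized very ample bundle $\cO_Y(1)$. Let $u$ be a variable of degree $-2$ and weight $1$.

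\begin{define}
$D^{sh}(Y)$ is the dg derived category of equivariant quasi-coherent dg modules over $\cO_Y[u^{\pm1}]$. The \textbf{sheared perfect complexes} are its compact objects.
\end{define}

An equivariant sheaf $E$ defines the object $E[u^{\pm1}]$, which we still denote by $E$, and (\ref{shearhom}) holds. We write $\mathbb H^*(Y,-)=\Hom^*(\cO_Y,-)$. The cohomology sheaves of an object are periodic, and we put $\cH=\cH^0\oplus\cH^1$. For $Y=\mathrm{Spec}\,R$, taking the part of weight zero identifies $D^{sh}(Y)$ with dg modules over $R$, where weight $j$ is placed in degree $2j$. In the same way, a graded dg module over $S$ localizes to an object of $D^{sh}(\J)$.

The bundles $\cO_Y(n)$ generate $\Perf(Y)$ under shifts, cones and summands. The Koszul complex of a set of generating sections shows that finitely many suffice. Let $\mathcal G$ be their sum. If $Y$ is smooth, then the diagonal is perfect, so it is built in finitely many steps from $\mathcal G^\vee\boxtimes\mathcal G$. It follows that every object of $\Perf(Y)$ is built from $\mathcal G$ with a bounded number of cones \cite[2.2.4, \S3.4]{BV}. That is, $\Perf(Y)$ is \emph{strongly generated}.

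\begin{thm}[{\cite[Theorem 2.7]{Le}}]\label{letz}
Let $\cT$ be a strongly generated, idempotent complete, $A$-linear triangulated category whose graded morphism spaces are finitely generated over $A$. Then every graded $A$-linear cohomological functor from $\cT$ to finitely generated graded $A$-modules is representable.
\end{thm}

\subsection{The equivalence}

For $F\in D_{K,\Lambda}(K)$, convolution makes $\bigoplus_{n\ge0}R\Hom(\Theta(-np),F)$ a graded left $\mathbf S$-module. By Proposition \ref{formal}, it localizes to an object $\kappa_0(F)$ of $D^{sh}(\J)$. For $F=\Theta(kp)$, this module agrees in large degrees with a shift of $\mathbf S$ in the index $n$, so $\kappa_0(\Theta(kp))\cong\cO(kp)$.

\begin{prop}\label{equiv}
$\kappa_0$ is an equivalence from $D_{K,\Lambda}(K)$ to $\Perf(\J)$.
\end{prop}

\begin{proof}
Let $\cT_p\subset\cT$ be the thick subcategories generated by the $\Theta(np)$, $n\in\Z$, and by the $\Theta(a)$, $a\in\Z^d$, respectively.

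\emph{Step 1. If $F\in\cT$ and $\kappa_0(F)=0$, then $F=0$.} For $a\in\Z^d$ put
$$N_a(F):=\bigoplus_{n\ge0}\Hom^*(\Theta(-a-np),F).$$
This is a finitely generated $S$-module. For $F=\Theta(b)$ that follows from Corollary \ref{homs} and Proposition \ref{ring}, and the property passes to cones and summands. The sheaf associated to $N_0(F)$ is $\cH(\kappa_0F)=0$, so $N_0(F)$ vanishes for large $n$. For large $k$, precomposition with $S(kp-a)$ therefore kills $N_a(F)$. So $N_a(F)$ is annihilated by the products $S(kp+a)S(kp-a)\subset S(2kp)$. For large $k$ these have no common zero on $\J$, so $N_a(F)$ also vanishes for large $n$. Taking $a=-a_\sigma$, we can apply Proposition \ref{detect} to $F*\Theta(np)$ for some $n$. Since $\Theta(np)$ is invertible, $F=0$.

\emph{Step 2. $\kappa_0$ restricts to an equivalence $\cT_p\to\Perf(\J)$.} Let $s_1,\dots,s_r$ be homogeneous generators of $S(p)$, and let $C_i$ be the cone of $s_i:\Theta(-p)[-\deg s_i]\to\delta$. For $F\in\cT_p$, the long exact sequence shows that the support of $\cH\kappa_0(C_i*F)$ lies in both the support of $\cH\kappa_0(F)$ and the zero set of $s_i$. By Step 1,
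\begin{equation}\label{koszul}
C_1*\dots*C_r=0.
\end{equation}
Thus $\delta$ is built from $\Theta(-p),\dots,\Theta(-rp)$. Convolving with $\Theta(kp)$ and iterating, we find that for any $n_0$, the objects $\Theta(-np)$ with $n\ge n_0$ generate $\cT_p$. For fixed $k$ and large $n$, the map
$$\Hom^*(\Theta(-np),\Theta(kp))\to\Hom^*(\cO(-np),\cO(kp))$$
is bijective, by Corollary \ref{homs}, Proposition \ref{ring} and Serre vanishing. Hence $\kappa_0$ is fully faithful on $\cT_p$. Its image is thick and contains generators of $\Perf(\J)$.

\emph{Step 3. $\cT_p=D_{K,\Lambda}(K)$.} Since $\J$ is smooth, $\cT_p$ is strongly generated. For $F\in D_{K,\Lambda}(K)$, apply Theorem \ref{letz} to $\Hom^*(-,F)$ on $\cT_p$. We obtain a triangle $F'\to F\to F''$ with $F'\in\cT_p$ and $\Hom^*(\cT_p,F'')=0$. If $F\in\cT$, then $F''=0$ by Step 1, so $\cT_p=\cT$. For general $F$, Proposition \ref{detect} now gives $F''=0$.
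\end{proof}

Comparing the endomorphisms of $\delta$ and $\cO_{\J}$ gives
\begin{equation}\label{acyclic}
H^0(\J,\cO)=A,\qquad H^i(\J,\cO)=0\quad\text{for }i>0.
\end{equation}

\subsection{Convolution}

The formality equivalence was chosen without regard to the convolution bifunctor, so $\kappa_0$ may need a correction. We find one by imitating Lazard's proof that a commutative formal group in characteristic zero is additive.

By derived Morita theory \cite{To}, a functor $D^{sh}(\J)^n\to D^{sh}(\J)$ that is dg and preserves colimits in each variable is given by a kernel in $D^{sh}(\J^{\,n}\times\J)$, unique up to isomorphism. The $n$-fold tensor product has kernel $\cO_\Delta$, where $\Delta$ is the small diagonal. Call a kernel \emph{diagonal} if $\cH^0\cong\cO_\Delta$ and $\cH^1=0$.

Transport convolution along $\kappa_0$, extend it by colimits, and let $\cK$ be its kernel. Then $\cH(\cK)$ is the sheaf associated to the trigraded module
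$$\bigoplus_{i,j,k\geq0}\Hom^*(\Theta(-kp),\Theta(ip)*\Theta(jp))=\bigoplus_{i,j,k\geq0}S((i+j+k)p).$$
By Corollary \ref{homs}, all three copies of $S$ act by multiplication. So $\cK$ is diagonal.

\begin{prop}\label{lazard}
Suppose a bifunctor with diagonal kernel $\cK$ is associative and commutative up to isomorphism. Then its conjugate by some autoequivalence with diagonal kernel is isomorphic to the tensor product.
\end{prop}

\begin{proof}
The truncation $\tau^{\le0}$ of a diagonal kernel is a dg $\C[u]$-module whose derived reduction modulo $u$ is $\cO_\Delta$. Inverting $u$ recovers the kernel. Diagonal kernels are thus deformations of $\cO_\Delta$ over $\C[u]$, automatically complete since $u$ has negative degree. They are described by Maurer-Cartan elements $\sum_{m\ge1}u^mc_m$, where $c_m\in R\mathrm{End}(\cO_\Delta)$ has degree $2m+1$ and weight $-m$. Say that a kernel has \emph{order at least $m$} if one can take $c_1=\dots=c_{m-1}=0$. The class
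$$[c_m]\in\Ext^{2m+1}(\cO_\Delta,\cO_\Delta)$$
is then an isomorphism invariant, because the equivariant automorphisms of $\cO_\Delta$ are scalars by (\ref{acyclic}). It vanishes exactly when the order is at least $m+1$. As $\J$ is smooth, the Ext groups vanish in large degrees. So for large $N$, a deformation modulo $u^N$ extends to $\C[u]$, uniquely up to isomorphism.

Composition of kernels is $\C[u]$-multilinear and commutes with reduction modulo powers of $u$. Hence a composite of diagonal kernels of order at least $m$ is another such kernel. Its class is a sum with one term for each factor, computed with the other factors undeformed.

To make this explicit, let $\cB$ be the derived restriction to the diagonal of the sheaf $\cO_\Delta$ on $\J\times\J$. The Hochschild-Kostant-Rosenberg theorem gives an isomorphism $\cB\cong\mathrm{Sym}(\Omega^1_{\J}[1])$ of commutative algebras with augmentation $\varepsilon$, in the ordinary equivariant derived category of $\J$. By adjunction, the class of a kernel with $n$ inputs is a morphism $\cB^{\otimes n}\to\cO[2m+1]$ of weight $-m$. Feeding a tensor product into one input pushes the kernel forward along a partial diagonal, which precomposes its class with the multiplication of $\cB$. Tensoring the output with a new input tensors the class with $\varepsilon$.

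Suppose $\cK$ has order at least $m$, with class $c$. In element notation, associativity and commutativity give
$$c(xy,z)+c(x,y)\varepsilon(z)=c(x,yz)+\varepsilon(x)c(y,z),\qquad c\circ\mathrm{flip}=c.$$
So $c$ composes to zero with the first arrow of
\begin{equation}\label{bar}
\cB^{\otimes3}\oplus\cB^{\otimes2}\xrightarrow{(\partial,\ 1-\mathrm{flip})}\cB^{\otimes2}\xrightarrow{\ \partial\ }\cB,
\end{equation}
where $\partial$ is the bar differential with coefficients in $\varepsilon$. If $\cB$ is replaced by the symmetric algebra of a vector space $V$, then (\ref{bar}) is exact. Indeed, the second bar homology is $\wedge^2V$, which is represented by the elements $x\otimes y-y\otimes x$. Polynomial functors are semisimple in characteristic zero, so the sequence splits naturally in $V$. The splitting is given by elements of the group rings of symmetric groups, and so persists for $V=\Omega^1_{\J}[1]$. We conclude that $c=-b\circ\partial$ for some $b:\cB\to\cO[2m+1]$ of weight $-m$.

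Now $b$ is a Hochschild cohomology class of the weight-graded dg algebra $R=R\mathrm{End}_{\J}(\mathcal G)$. A cocycle representing $u^mb$ defines a coderivation of the bar construction of $R[u]/u^N$, which is nilpotent, has degree zero and commutes with the differential. Its exponential is an $A_\infty$-automorphism, possibly with a nilpotent constant term. Twisting the diagonal bimodule by it gives a deformation with class $b$, whose inverse comes from $-b$. Taking $N$ large, we obtain an invertible diagonal kernel $\mathcal L$ of order at least $m$ with class $b$. The conjugate $\mathcal L^{-1}\circ\cK\circ(\mathcal L,\mathcal L)$ has class
$$c(x,y)+b(x)\varepsilon(y)+\varepsilon(x)b(y)-b(xy)=(c+b\circ\partial)(x,y)=0.$$
It has order at least $m+1$, and is still associative and commutative. After finitely many steps the kernel becomes $\cO_\Delta$.
\end{proof}

\subsection{Proving the theorems of \S\ref{intro}}

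\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa$ be the composite of $\kappa_0$ with the autoequivalence from Proposition \ref{lazard}. It is an equivalence by Proposition \ref{equiv}, and it takes convolution to tensor product. It therefore takes the unit $\delta$ to the unit $\cO_{\J}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{peterson}]
Forget the equivariant structures on the polytope sheaves. By Proposition \ref{schubert}, the algebra $\mathbf S$ is replaced by $\mathbf S\otimes_{C^*(BK)}\C$. By Proposition \ref{formal} this is formal, with cohomology $S_0:=S\otimes_A\C=\bigoplus_nH_*(\Gr_{nP})$. The scheme $Y=\mathrm{Proj}\,S_0$ is the fibre of $\J$ over the regular nilpotent $e\in\lie s$. Each $H_*(\Gr_{nP})$ injects into $H_*(\Gr)=\cO(\check G_e)$, so $Y$ is the reduced closure of the centralizer $\check G_e$ in the wonderful compactification. That closure is the Peterson variety \cite{Bal1}.

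The construction of $\kappa_0$ now gives a functor $D_\Lambda(K)\to D^{sh}(Y)$. The relation (\ref{koszul}) still holds. So the last part of Step 2 above, which does not use smoothness, shows that this functor identifies $\Perf(Y)$ with the thick subcategory $\cT_0$ generated by the $\Theta(np)$. By Step 3, $\cT_0$ contains the underlying complex of every object of $D_{K,\Lambda}(K)$.

Let $F\in D_\Lambda(K)$ lie in degrees $\ge b$. Let $\alpha:K\times K\to K$ be the conjugation action, and put $F^{av}=pr_{2*}\alpha^*F$. This complex has an equivariant structure and is microsupported in $\Lambda$, so it lies in $\cT_0$. Since $\Lambda$ is conormal to the conjugacy classes, $\alpha^*F$ is locally constant along the first factor, which is $2$-connected. Restriction to $1\times K$ thus gives a map $F^{av}\to F$ whose cone $F_1\in D_\Lambda(K)$ lies in degrees $\ge b+2$. Iterating gives maps $F\to F_k$ whose fibres lie in $\cT_0$, with $F_k$ in degrees $\ge b+2k$. As $F$ is bounded, this map is zero for large $k$. Then $F$ is a summand of the fibre, so $F\in\cT_0$.
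\end{proof}

\begin{example}
For $K=SU(2)$, the Lagrangian $\Lambda$ is the union of the zero section and the cotangent fibre at the identity. Here $\J=\mathbb P^1\times\mathbb A^1$, with coordinates of weights $-1$ and $2$. Theorem \ref{peterson} identifies $\Perf(\mathbb P^1)$ with the constructible complexes on $S^3$ that are locally constant away from one point. As a check on the grading, (\ref{shearhom}) places the endomorphisms of the skyscraper sheaf at the origin in degrees $0$ and $3$, like those of $\C_{S^3}$.
\end{example}

\section{Representation varieties}\label{reps}

If $f:Y\to K$ is an equivariant analytic map from a compact manifold, then $SS(f_*\C)$ consists of covectors $(f(y),\xi)$ with $\xi\circ df_y=0$. We apply this to the map associated with a crosscap.

\begin{lem}\label{crosscap}
Let $f:K\to K$ be given by $f(k)=\zeta k^2$. If $\{\xi\in\lie t^*\mid w_0\xi=-\xi\}$ is a union of cones of $\Sigma$, then $f_*\C\in D_{K,\Lambda}(K)$.
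\end{lem}

\begin{proof}
The condition $\xi\circ df_k=0$ says that $\Ad_k\xi=-\xi$. After conjugating, we may suppose that $\xi\in\sigma^\circ$ with $\sigma\in\Sigma^+$. Then $k^2\in L_\sigma$ and $w_0\xi=-\xi$. By hypothesis, $w_0v=-v$ for each ray generator $v$ of $\sigma$. The irreducible representation of $K$ with highest weight $v$ therefore has an invariant bilinear form $\beta$, whose symmetry sign is $(-1)^{\langle v,2\check\rho\rangle}=e^v(\zeta)$.

Regard $\xi$ as an element of $\lie t$ by an invariant inner product. Its extreme eigenspaces in this representation are the highest and lowest weight lines, and $k$ interchanges them. So for a highest weight vector $w$,
$$0\neq\beta(w,kw)=\beta(kw,k^2w)=e^v(k^2)e^v(\zeta)\beta(w,kw).$$
Thus $e^v(\zeta k^2)=1$ for all such $v$, which means that $f(k)\in H_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surfaces}]
Put $\mathcal C=\kappa(f_*\C)$, with $f$ as in Lemma \ref{crosscap}. The functor that sends $F$ to its equivariant cohomology over the conjugacy class of $c$ takes values in finitely generated $A$-modules. By Theorem \ref{letz}, applied to the opposite category of $D_{K,\Lambda}(K)$, it has the form $\Hom^*(F^c,-)$. Let $\mathcal E_c$ be the dual of $\kappa(F^c)$, so that this functor is $\mathbb H^*(\J,\kappa(F)\otimes\mathcal E_c)$.

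The variety $\mathcal R_K^g(c)$ is the fibre of $(k_0,\dots,k_g)\mapsto f(k_0)\cdots f(k_g)$ over $\zeta^{g+1}c$. By base change, its $Z_K(c)$-equivariant cohomology is the equivariant cohomology of $(f_*\C)^{*(g+1)}$ over the conjugacy class of $\zeta^{g+1}c$. By Theorem \ref{main}, $\kappa$ sends this complex to $\mathcal C^{\otimes(g+1)}$.
\end{proof}

Orientable surfaces need no condition on the fan. Let $\mu:K\times K\to K$ be the commutator map. A covector $\xi$ annihilates the image of $d\mu_{(k,l)}$ only if $k,l\in K_\xi$ \cite{Go}. In that case $\mu(k,l)\in[K_\xi,K_\xi]$, so $\mu_*\C\in D_{K,\Lambda}(K)$. The same proof gives the following.

\begin{cor}
For every admissible fan, all $g\ge1$ and all $c\in K$,
$$H^*_{Z_K(c)}\Big(\big\{(k_i,l_i)\in K^{2g}\ \big|\ \textstyle\prod_{i=1}^g[k_i,l_i]=c\big\}\Big)\cong\mathbb H^*\big(\J,\ \kappa(\mu_*\C)^{\otimes g}\otimes\mathcal E_c\big).$$
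\end{cor}

\end{document}
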